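\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\proof}{{\sc Proof.} \ }
\newcommand{\qed}{\hfill$\Box$ \vskip.2cm}
\newcommand{\step}[2]{\smallskip{\bf Step #1.} {\it #2.}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\title{Classification of blow-up profiles for the parabolic-elliptic\\ Keller-Segel system in dimensions $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We classify the finite time singularities of nonconstant, radially nonincreasing solutions of the parabolic-elliptic Keller-Segel system, in a ball or in $\R^n$, for all $n\ge3$. No assumption is made on the mass, the blowup set, the blowup rate or monotonicity in time.

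We show that blowup occurs only at the origin and that $|x|^2u(x,T)$ tends to a limit $L$ with $0<L\le4(n-2)$. Blowup is of type~II if and only if $L=2(n-2)$. For both types we find an equivalent of $u(x,t)$ as $(x,t)\to(0,T)$. For $n\ge10$ there are only two behaviors: either $L=4(n-2)$ and $u$ is asymptotic to the explicit self-similar solution, or $L=2(n-2)$ and $u$ is asymptotic to a concentrating steady state. Both occur for every $n\ge10$. In particular, type~II blowup exists in the borderline dimension $n=10$.
\end{abstract}

\section{Introduction and main results}

Let $n\ge3$ and let $\Omega$ be either the ball $B_R\subset\R^n$ or $\R^n$. We study the chemotaxis system
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
u_t=\Delta u-\nabla\cdot(u\nabla v), & x\in\Omega,\ t>0,\\[1mm]
0=\Delta v+u-\mu, & x\in\Omega,\ t>0,\\[1mm]
\partial_\nu u=\partial_\nu v=0, & x\in\partial\Omega,\ t>0,\\[1mm]
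u(x,0)=u_0(x), & x\in\Omega.
\end{array}\right.
\end{equation}
Here $\mu$ is the mean value of $u_0$ if $\Omega=B_R$, and $\mu=0$ if $\Omega=\R^n$. The function $v$ is taken radial, and we assume that
\begin{equation}\label{i0}
0\le u_0\in L^\infty(\Omega)\ \hbox{ is radial, nonincreasing in $|x|$ and nonconstant.}
\end{equation}
Let $T$ be the existence time of the maximal classical solution. If $T<\infty$, then $\|u(t)\|_\infty=u(0,t)\to\infty$ as $t\to T$. Blowup is of type~I if $(T-t)u(0,t)$ stays bounded, and of type~II otherwise. The blowup set $B(u_0)$ consists of the points near which $u+|\nabla v|$ is unbounded as $t\to T$. Outside this set, the final profile $U(x):=\lim_{t\to T}u(x,t)$ exists.

Three kinds of special solutions in $\R^n$ will appear. The first is the singular steady state $2(n-2)|x|^{-2}$. The second is the regular steady state $\Phi=e^g$, where $g$ is radial, $\Delta g+e^g=0$ and $g(0)=0$. The third are the self-similar solutions $(T-t)^{-1}F(|x|/\sqrt{T-t})$. One of these is explicit \cite{BCKSV}, with
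\begin{equation}\label{F0}
F_0(y)=\frac{4(n-2)(2n+y^2)}{(2(n-2)+y^2)^2},
\end{equation}
and there are infinitely many for $3\le n\le9$ (see \cite{Sen,NWZ}).

Souplet and Winkler \cite{SW} proved that $U(x)\le C|x|^{-2}$ whenever $B(u_0)\ne\R^n$. They obtained the reverse inequality under the further condition
\begin{equation}\label{i2}
u_0\in C^1(\overline\Omega),\qquad r^{n-1}u_{0,r}(r)+u_0(r)\int_0^r(u_0(s)-\mu)s^{n-1}\,ds\ge0\quad\hbox{for all $r=|x|$, $x\in\Omega$}.
\end{equation}
They asked whether $|x|^2U(x)$ has a limit at $0$, and whether $B(u_0)=\R^n$ is possible. For $\Omega=\R^n$, Bai and Zhou \cite{BZ} showed that the limit exists in $[0,\infty)$, assuming $B(u_0)\ne\R^n$ and a condition on $u_0$ at infinity. Chabi and Souplet \cite{CS} then treated type~I blowup with $B(u_0)\neq\R^n$ (and with Dirichlet conditions on $v$ in a ball). They proved that the limit is positive and that $u$ is equivalent to a self-similar solution near $(0,T)$. This covers $3\le n\le9$, where such blowup is always of type~I \cite{MS11,CS}. For $n\ge10$, the positivity of the limit was left open in \cite{CS}, as was the question on the blowup set in all dimensions.

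Our first theorem answers these questions and determines the limit for $n\ge10$.

\begin{theo}\label{th1}
Let $n\ge3$, assume (\ref{i0}) and let $T<\infty$. Then $B(u_0)=\{0\}$, and the limit
$$L:=\lim_{x\to0}|x|^2U(x)$$
exists and satisfies $0<L\le4(n-2)$. Blowup is of type~II if and only if $L=2(n-2)$. Moreover:

(i) If $3\le n\le9$, then $L\ne2(n-2)$, and $L$ belongs to a countable set depending only on $n$.

(ii) If $n\ge10$, then $L=2(n-2)$ or $L=4(n-2)$.
\end{theo}

The number $L$ determines the space-time behavior, up to the knowledge of $u(0,t)$ in the type~II case.

\begin{theo}\label{th2}
Under the assumptions of Theorem \ref{th1}, the following holds.

(i) There exist $c,C,r_0>0$ such that
\begin{equation}\label{two}
c\le\Bigl(\frac1{u(0,t)}+|x|^2\Bigr)u(x,t)\le C,\qquad |x|\le r_0,\ T/2\le t<T.
\end{equation}

(ii) If $L\ne2(n-2)$, there is a unique self-similar profile $F$ with $\lim_{y\to\infty}y^2F(y)=L$, and
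$$u(x,t)=\frac{1+o(1)}{T-t}\,F\Bigl(\frac{|x|}{\sqrt{T-t}}\Bigr)\quad\hbox{as }(x,t)\to(0,T).$$
If $L=4(n-2)$, and hence for every type~I blowup with $n\ge10$, then $F=F_0$.

(iii) If $L=2(n-2)$, then $(T-t)u(0,t)\to\infty$ and
$$u(x,t)=(1+o(1))\,u(0,t)\,\Phi\bigl(\sqrt{u(0,t)}\,x\bigr)\quad\hbox{as }(x,t)\to(0,T).$$
\end{theo}

Type~II solutions that concentrate a steady state have been constructed for $n\ge11$ in \cite{MS07,HQSW}. For $n=10$, they are predicted formally in \cite{HQSW}, where their construction is left open. The last theorem gives their existence for all $n\ge10$. It also answers the question, recorded in \cite{CS}, of whether (\ref{i2}) forces type~I blowup.

\begin{theo}\label{th3}
Let $n\ge10$.

(i) If (\ref{i0}) and (\ref{i2}) hold and $T<\infty$, then blowup is of type~I and $L=4(n-2)$.

(ii) Let $\Omega=\R^n$ and let $\varphi\in L^1(\R^n)$ satisfy (\ref{i0}). Then
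$$\lambda^*:=\sup\{\lambda>0;\ \hbox{the solution with $u_0=\lambda\varphi$ is global}\}\in(0,\infty),$$
and the solution with $u_0=\lambda^*\varphi$ undergoes type~II blowup in finite time.
\end{theo}

\section{Remarks and discussion}

\hskip3mm (i) The upper bound on $L$ is attained by (\ref{F0}) in every dimension. By Theorems \ref{th1} and \ref{th3}, type~II blowup occurs in $\R^n$ under (\ref{i0}) if and only if $n\ge10$. Radial monotonicity cannot be dropped: there are radial solutions with logarithmically larger profiles \cite{NNZ}, and others that concentrate mass \cite{CGMN}.

\smallskip
\hskip3mm (ii) The model for our results is the theory of Matano and Merle \cite{MM04,MM09,MM11} for the supercritical equation $u_t=\Delta u+u^p$. There too, type~II blowup is characterized by a singular steady state and is found at thresholds. That theory rests on an energy in similarity variables, which is not available here. We use a barrier (Lemma~\ref{eps}) and a zero number argument that is stable under perturbation (Lemma~\ref{chain}).

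\smallskip
\hskip3mm (iii) The dichotomy for $n\ge10$ comes from a Liouville theorem for self-similar profiles (Proposition~\ref{liou}). The idea of finding a monotone weighted derivative of the profile is taken from Bizo\'n and Wasserman's work on the harmonic map flow \cite{BW}. Discreteness of profiles through analyticity follows an idea of \cite{PQ}. For zero numbers in asymptotically autonomous problems, see \cite{CP}.

\smallskip
\hskip3mm (iv) For type~I blowup with $\mu=0$ and $B(u_0)=\{0\}$, convergence to some self-similar solution is due to \cite{GMS,CS}. The passage from similarity variables to the variables $(x,t)$ is from \cite{MM09,CS}. Backward uniqueness and the exclusion of type~II blowup for $n\le9$ are used as in \cite{MM04,MS11,CS}. We include these arguments, as they are short and we need them for $\mu>0$.

\smallskip
\hskip3mm (v) In a ball, the proofs apply unchanged to the problem with $\mu=0$ and $\partial_\nu u-u\partial_\nu v=v=0$ on $\partial\Omega$, considered in \cite{CS}. Indeed, the function $w$ below is again constant on the boundary, and (\ref{up}) still holds by \cite[Section~2, (vi)]{SW}.

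\smallskip
\hskip3mm (vi) We do not determine the rate of $u(0,t)$ in the type~II case, and we do not construct type~II solutions in a ball.

\medskip
Section 3 contains known results and notation. Section 4 deals with the blowup set and (\ref{two}). Self-similar profiles are studied in Section~5, and convergence to them in Section~6. Theorems \ref{th1} and \ref{th2} are completed in Section~7, and Theorem \ref{th3} is proved in Section~8.

\section{Preliminary results}

Throughout, $N:=n-2$, $\tilde\mu:=\mu/n$, $r=|x|$, and $\tilde\Delta:=\partial_r^2+\frac{n+1}r\partial_r$ is the radial Laplacian of $\R^{n+2}$. We work with
$$w(r,t):=r^{-n}\int_0^rs^{n-1}u(s,t)\,ds,\qquad q(t):=\frac1{w(0,t)}=\frac n{u(0,t)}.$$
The following is contained in \cite[Propositions 3.1, 3.2, 3.4, 3.5 and Theorems 1.1, 1.3]{SW}.

\begin{prop}\label{known}
Assume (\ref{i0}).

(i) We have $u\ge0$, $u_r\le0$, $w_r\le0$, $v_r=-r(w-\tilde\mu)$, $u=nw+rw_r$ and
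\begin{equation}\label{w}
w_t=\tilde\Delta w+(nw+rw_r)(w-\tilde\mu),
\end{equation}
with $w(R,t)=\tilde\mu$ if $\Omega=B_R$. If $u_0\in L^1$, then $\|u(t)\|_1$ is constant. If (\ref{i2}) holds, then $w_t\ge0$.

(ii) If $T<\infty$ and $B(u_0)\ne\R^n$, then $B(u_0)=\{0\}$ and, for some $C,r_0>0$,
\begin{equation}\label{up}
u(r,t)+w(r,t)\le C(q(t)+r^2)^{-1},\qquad r\le2r_0,\ 0<t<T.
\end{equation}

(iii) If $\Omega=\R^n$ and $\int u_0e^{-|x|^2}dx$ exceeds a certain constant $c(n)$, then $T<\infty$.
\end{prop}

The bound on $w$ in (\ref{up}) follows by averaging the bound on $u$. Since $\tilde\Delta w=u_r/r\le0$ and $u\le nw$, we have
\begin{equation}\label{ode}
w_t\le nw^2,\qquad\hbox{hence}\qquad q'\ge-n\quad\hbox{and}\quad q(t)\le n(T-t).
\end{equation}
Also, $w\ge\tilde\mu$ is a supersolution of the heat equation. If $T<\infty$, it is thus bounded below by a positive constant for bounded $r$ and $t\in[T/2,T)$. Under (\ref{up}), interior parabolic estimates applied to $\rho^2w(\rho r,t_0+\rho^2t)$ give, after decreasing $r_0$,
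\begin{equation}\label{ut}
|u_t|+|w_t|\le Cr^{-4},\qquad 0<r\le r_0,\ T/2\le t<T.
\end{equation}

We write $\Z(h)$ for the number of sign changes of $h$. We use the following two results, from \cite{An,CP} (see also \cite[Theorem 52.28]{QS}) and \cite{ESS} respectively.

\begin{lem}\label{zero}
Let $J\subset[0,\infty)$ be a compact interval. Let $h\not\equiv0$ be a classical solution of $h_t=\tilde\Delta h+arh_r+bh$ in $J\times(t_1,t_2)$, with smooth radial coefficients $a,b$ and with $h_r(0,t)=0$ if $0\in J$. Assume that, at each nonzero endpoint of $J$, $h$ vanishes either never or identically. Then $\Z(h(\cdot,t))$ is finite and nonincreasing. If $h=h_r=0$ at a point of $J\times\{t_0\}$, then $\Z(h(\cdot,t))>\Z(h(\cdot,t'))$ for $t<t_0<t'$.
\end{lem}

In particular, multiple zeros occur only at isolated times. Any zero at $r=0$ is multiple.

\begin{lem}\label{bu}
Let $h$ be a bounded classical solution of $|h_t-\Delta h|\le C(|h|+|\nabla h|)$ in $\{x\in\R^d;\ |x|>1\}\times[t_1,t_2]$. If $h(\cdot,t_2)=0$, then $h\equiv0$.
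\end{lem}

Finally we recall the steady states. With $D:=r\partial_r$, $m:=r^2w$ and $k:=r^2u$, equation (\ref{w}) reads
\begin{equation}\label{mk}
r^2m_t=Dk+(m-2-\tilde\mu r^2)k,\qquad k=Dm+Nm.
\end{equation}
For $\mu=0$, steady states solve the planar system
\begin{equation}\label{plane}
Dm=k-Nm,\qquad Dk=(2-m)k.
\end{equation}
In $\{k>0\}$, the function $E=k-2N\log k+\frac12(m-2)^2$ satisfies $DE=-N(m-2)^2$. So all orbits in $\{k>0\}$ tend to $(2,2N)$ as $r\to\infty$, and in particular $|x|^2\Phi(x)\to2N$. The eigenvalues at $(2,2N)$ solve $\lambda^2+N\lambda+2N=0$. This point is therefore a sink, and it is a focus when $n\le9$.

For any $\mu\ge0$, consider the stationary version of (\ref{mk}) as an autonomous system in $(m,k,r^2)$. The unstable manifold of $(2,2N,0)$ provides a steady state $w_*$ with $r^2w_*\to2$ as $r\to0$. It exists for all $r>0$, since $m,k>0$ and $Dk\le(2+\tilde\mu r^2)k$. For $\mu=0$ we have $w_*=2r^{-2}$.

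\section{Blowup set and lower estimate: proof of Theorem \ref{th2}(i)}

In Sections 4, 6 and 7, unless otherwise stated, (\ref{i0}) holds and $T<\infty$.

\begin{prop}\label{single}
We have $B(u_0)=\{0\}$.
\end{prop}

\proof By Proposition \ref{known}(ii), it suffices to show that $B(u_0)\ne\R^n$ when $\Omega=\R^n$. Let $\ell=\lim_{r\to\infty}u_0(r)$. We claim that $\ell T<1$.

Otherwise $T_0:=1/\ell\le T$. Then the function
$$Y(y,s):=e^{-s}w(e^{-s/2}y,T_0-e^{-s})-1/n$$
exists for all $s\ge-\log T_0$. It is initially positive, because $u_0$ is nonconstant. It solves
$$Y_s=\tilde\Delta Y-2\gamma yY_y+Y+nY^2+yYY_y,\qquad\gamma=\frac{n-2}{4n}.$$
Let $\langle\cdot\rangle$ be the average over $\R^{n+2}$ with weight $e^{-\gamma y^2}$. Integration by parts and Jensen's inequality give
$$\frac d{ds}\langle Y\rangle=\langle Y\rangle+\Bigl\langle\Bigl(\frac{n-2}2+\gamma y^2\Bigr)Y^2\Bigr\rangle\ge\langle Y\rangle+\frac{n-2}2\langle Y\rangle^2.$$
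This contradicts the global existence of $Y$, and proves the claim.

Since $nw(r,0)\to\ell$ as $r\to\infty$, (\ref{ode}) now gives $1/w(r,t)\ge1/w(r,0)-nT\ge c>0$ for large $r$. So $u\le nw$ and $|v_r|=rw$ remain locally bounded there. \qed

The lower estimate rests on the following regularity criterion. It requires smallness only on the lateral boundary.

\begin{lem}\label{eps}
For each $A\ge1$ there is $\delta\in(0,1/3]$ with the following property. Let $w\ge0$ be a classical solution of (\ref{w}) in $[0,1]\times[-2,0]$, for some $\tilde\mu\ge0$. Assume that $nw+rw_r\ge0$, $r^2w\le A$ and $w(1,t)\le\delta$. Then $w(r,0)\le(1+r^2)^{-1}$ on $[0,1]$.
\end{lem}

\proof Since $k\ge0$, $w$ is a subsolution of the equation with $\tilde\mu=0$, and $r^Nm$ is nondecreasing in $r$. Put
$$\gamma=2A,\qquad\eps=\min\Bigl\{\frac13,\ \frac AN(4A)^{-\gamma/N}\Bigr\},\qquad\kappa=\frac\eps{2A},\qquad\delta=\eps\kappa^N.$$
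Fix $t_1\in[-1,0]$. In the region $t_1-1\le t<t_1$, $\kappa(t_1-t)\le r\le1$, let
$$\bar m=\eps+A(2\xi^N-\xi^{N+\gamma}),\qquad\xi=\kappa(t_1-t)/r\in(0,1].$$
Then $\bar k:=D\bar m+N\bar m=N\eps+A\gamma\xi^{N+\gamma}$, and
\begin{align*}
D\bar k+(\bar m-2)\bar k&=-N\eps(2-\bar m)-A\gamma\xi^{N+\gamma}(N+\gamma+2-\bar m)\\
&\le-\tfrac32N\eps+2A\xi^N(N\eps-A\xi^\gamma)\le-N\eps.
\end{align*}
For the last inequality, note that either $4A\xi^N\le1$ or $A\xi^\gamma\ge N\eps$. On the other hand, $r^2\bar m_t\ge-2AN\kappa=-N\eps$. So $\bar m$ is a supersolution of (\ref{mk}) with $\tilde\mu=0$.

Where $\xi=1$ we have $\bar m>A\ge m$. On the rest of the parabolic boundary we have $r\ge\kappa$, hence $m\le\delta r^{-N}\le\eps\le\bar m$. Therefore $m\le\bar m$. Letting $t\to t_1$, we obtain $m\le1/3$ in $(0,1]\times[-1,0]$.

Next, any function $\bar w=(b(t)+r^2)^{-1}$ with $b>0$ and $b'\le n-2$ is a supersolution, because
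\begin{equation}\label{super}
\tilde\Delta\bar w+(n\bar w+r\bar w_r)\bar w=-(n+4)\bar w^2+6r^2\bar w^3\le-(n-2)\bar w^2.
\end{equation}
We compare $w$ with $\bar w$ on $[0,1]\times[-1,0]$, taking $b(t)=t+1+b_0$ with $b_0>0$ small. This gives the result. \qed

{\sc Proof of Theorem \ref{th2}(i).} We first show that $r^2w(r,t)\ge c>0$ whenever $2q(t)\le r^2\le r_0^2$ and $t\ge T/2$. If not, there are such points $(r_i,t_i)$ with $r_i^2w(r_i,t_i)\to0$, and necessarily $r_i\to0$. The functions $w_i(r,t)=r_i^2w(r_ir,t_i+r_i^2t)$ are bounded by $Cr^{-2}$. A subsequence converges locally uniformly in $(0,\infty)\times(-\infty,0]$ to a nonnegative supersolution of the heat equation that vanishes at $(1,0)$. By the strong maximum principle, this limit is zero. Lemma~\ref{eps} then gives $w_i(0,0)\le1$ for large $i$, whereas $w_i(0,0)=r_i^2/q(t_i)\ge2$.

Using $w_r\le0$ in the region $r^2<2q(t)$, we conclude that
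\begin{equation}\label{twow}
c\le(q(t)+r^2)w(r,t)\le C,\qquad r\le r_0,\ T/2\le t<T.
\end{equation}
We pass to $u$ as in \cite{SW}. For $K>1$ and $Kr\le r_0$, the monotonicity of $u$ gives
$$\frac{(Kr)^n}n\,u(r,t)\ge(Kr)^nw(Kr,t)-r^nw(r,t)\ge(cK^{n-2}-C)\frac{r^n}{q(t)+r^2}.$$
Taking $K$ large and decreasing $r_0$, we obtain (\ref{two}). \qed

\begin{lem}\label{mono}
For $t$ close to $T$ we have $q'(t)<0$. Moreover, there is $r_1>0$ such that the number of sign changes of $w(\cdot,t)-w_*$ in $(0,r_1)$ stays bounded as $t\to T$.
\end{lem}

\proof The functions $w_t$ and $w-w_*$ solve linear parabolic equations, and $w-w_*<0$ near $r=0$, locally uniformly in $t<T$. Suppose that Lemma~\ref{zero} can be applied to each of them, up to some fixed radius and for $t$ close to $T$. Then the second assertion follows. Also, $w_t(0,t)$ vanishes only finitely many times near $T$, and since $w(0,t)\to\infty$, the first assertion follows.

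In a ball we use the radius $R$, where both functions are constant in time. In $\R^n$, the solution $w$ is smooth up to $t=T$ for $r>0$. It suffices to show that $\bar w:=w(\cdot,T)$ is not a steady state, for then each of the two functions is nonzero at some point $(r,T)$.

Suppose that $\bar w$ is a steady state. By (\ref{two}), it corresponds to an orbit of (\ref{plane}) with $k>0$. Hence $r^2\bar w$ is bounded for $r\ge1$. The function $h=w-\bar w$ solves $h_t-\tilde\Delta h=uh+\bar w(nh+rh_r)$, whose coefficients are bounded for $r\ge1$. By Lemma \ref{bu}, $h=0$ for $r\ge1$ and $t\ge T/2$. By Lemma \ref{zero}, the same holds for all $r>0$. This is absurd, since $w(\cdot,t)$ is bounded for $t<T$ and $\bar w$ is not. \qed

\section{Self-similar profiles}

The function $(T-t)^{-1}\phi(r/\sqrt{T-t})$ solves (\ref{w}) with $\mu=0$ if and only if
\begin{equation}\label{prof}
\phi''+\Bigl(\frac{n+1}y-\frac y2\Bigr)\phi'-\phi+(n\phi+y\phi')\phi=0.
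\end{equation}
The corresponding profile of $u$ is $F=n\phi+y\phi'$. Let $\phi_\alpha$ be the solution with $\phi(0)=\alpha>0$ and $\phi'(0)=0$. It depends analytically on $\alpha$. We have the particular solutions
$$\phi_*(y)=\frac2{y^2},\qquad\phi_{\alpha_0}(y)=\frac4{2N+y^2}\quad\hbox{with }\alpha_0=\frac2N,$$
and the second one corresponds to $F_0$. Set $\sigma=y^2/2$ and $X=\sigma\phi$, and let a dot stand for $\sigma\,d/d\sigma$. Then (\ref{prof}) becomes
\begin{equation}\label{X}
2\ddot X+(N-2+2X-\sigma)\dot X+NX(X-1)=0.
\end{equation}
This is linear in $\dot X$, so a solution can be continued as long as $X$ stays bounded.

\begin{lem}\label{infty}
(i) If a solution $X$ of (\ref{X}) is bounded near $\infty$, then $\dot X=O(1/\sigma)$, and $X$ has a limit $X_\infty$ which determines it uniquely.

(ii) For each $A>0$, there exist $\sigma_0>0$ and an analytic function $h$ on $(-A-1,A+1)$ such that $|X|\le A$ on $[\sigma_0,\infty)$ implies $\dot X(\sigma_0)=h(X(\sigma_0))$. Conversely, Cauchy data on the graph of $h$ give solutions for which $(X,\dot X)$ is bounded on $[\sigma_0,\infty)$ and depends continuously on $X(\sigma_0)$ in the uniform norm.
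\end{lem}

\proof With $p=\dot X$ and $f(X,p)=\frac12[(N-2+2X)p+NX(X-1)]$, we have
$$\frac{dX}{d\sigma}=\frac p\sigma,\qquad\frac{dp}{d\sigma}=\frac p2-\frac{f(X,p)}\sigma.$$
Let $|X|\le A$ on $[\sigma_0,\infty)$, and let $K$ and $\sigma_0$ be large in terms of $A$ and $n$. If $|p|>K/\sigma$ at some point, then $|p|$ grows exponentially from there on, which is impossible. So $|p|\le K/\sigma$ and $X_\infty$ exists. For $\sigma_*\in\{\sigma_0,\infty\}$ and $a=X(\sigma_*)$, we then have
$$X(\sigma)=a+\int_{\sigma_*}^\sigma\frac{p(\tau)}\tau\,d\tau,\qquad p(\sigma)=\int_\sigma^\infty e^{(\sigma-\tau)/2}\,\frac{f(X,p)(\tau)}\tau\,d\tau.$$
Let $a$ be complex with $|a|<A+1$. For large $\sigma_0$, the right-hand sides define a contraction of the set $\{|X|\le A+2,\ \sigma^{1/2}|p|\le1\}$, for the norm $\sup|X|+\sup\sigma^{1/2}|p|$, with Lipschitz constant $O(\sigma_0^{-1/2})$. The fixed point is holomorphic in $a$. The choice $\sigma_*=\infty$ gives (i), and $\sigma_*=\sigma_0$ gives (ii). \qed

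Comparison with the solutions $X\equiv0$, $X\equiv1$ and $X=2\sigma/(N+\sigma)$ shows that
\begin{equation}\label{uniq}
X_\infty=0,\ 1,\ 2\quad\hbox{only for}\quad\phi=0,\ \phi_*,\ \phi_{\alpha_0},\quad\hbox{respectively}.
\end{equation}

\begin{lem}\label{null}
Let $A,y_0>0$.

(i) If $\phi$ solves (\ref{prof}) and $0<y^2\phi\le A$ on $(0,y_0]$, then either $\phi=\phi_*$ or $y^2\phi\to0$ as $y\to0$.

(ii) For almost all Cauchy data at $y_0$ with $0<y_0^2\phi(y_0)<A$, the function $y^2\phi$ leaves $(0,A)$ both in $(0,y_0)$ and in $(y_0,\infty)$.
\end{lem}

\proof (i) With $D=y\partial_y$, $m=y^2\phi$ and $k=Dm+Nm$, we have the autonomous system
$$Dm=k-Nm,\qquad Dk=(2-m)k+\sigma(k-Nm),\qquad D\sigma=2\sigma.$$
By the mean value theorem, $Dm$ is bounded at some point of each unit interval of $\log y$. By Gronwall's lemma, it is then bounded on $(0,y_0]$. At a zero of $k$ we have $Dk<0$, so $k$ has a fixed sign near $y=0$. This sign is positive, since otherwise $y^Nm$ would be decreasing and $m$ unbounded.

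The limit set of $(m,k)$ as $y\to0$ is therefore a compact invariant set of (\ref{plane}) in $\{m,k\ge0\}$. If it meets $\{k>0\}$, it contains the sink $(2,2N)$. The term $\sigma(k-Nm)$ vanishes at this point. Hence a quadratic Lyapunov function of the sink is nonincreasing along the solution, as long as the solution is close to the sink and $\sigma$ is small. Since this function tends to $0$ along a sequence $y\to0$, we get $m\equiv2$. Otherwise the limit set lies in $\{k=0\}$, where $Dm=-Nm$, and it reduces to the origin.

(ii) The eigenvalues of the above system at the origin are $-N,2,2$. By (i), solutions other than $\phi_*$ that stay in the strip for $y\le y_0$ lie on the two-dimensional unstable manifold. This manifold meets the plane $\sigma=y_0^2/2$ transversally, hence in a null set. The data of solutions that stay in the strip for $y\ge y_0$ form a null set by Lemma \ref{infty}(ii). \qed

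We now study $\phi=\phi_\alpha$ on the maximal interval $[0,\sigma^*)$ where it exists and is positive. Define
$$\eta=-\frac{\dot X}X,\qquad P=\frac d{d\sigma}\frac1\phi=\frac{1+\eta}X,\qquad G=\dot P,\qquad H=\frac1\phi-\sigma P=-\frac{\sigma\eta}X.$$
Equation (\ref{X}) gives the first two identities below, and differentiating the second gives the third:
\begin{align}
2\dot\eta&=(X-1-\eta)(N-2\eta)+\sigma\eta,\label{eta}\\
2G&=N(1-P)+\eta\,(\sigma/X+4P-2),\label{G}\\
2\dot G&=(\sigma-N+4+8\eta-2X)G-2\eta(1+\eta)(2P-1).\label{Gdot}
\end{align}
We also have $\dot H=-\sigma G$ and $\dot\eta=XG-\eta(1+\eta)$. At the origin,
\begin{equation}\label{origin}
\eta(0)=-1,\qquad P(0)=\frac{n-1/\alpha}{n+2},\qquad G=\frac{2\alpha P(0)(2P(0)-1)}{N+6}\,\sigma+O(\sigma^2).
\end{equation}
Note that $P(0)>1/2$ if and only if $\alpha>\alpha_0$.

\begin{lem}\label{max}
At any point where $\eta>0$, $\dot\eta=0$ and $\ddot\eta\le0$, we have $X\ge1$ and $\sigma\le N-2\eta$.
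\end{lem}

\proof Differentiating (\ref{eta}), we get $2\ddot\eta=\eta(\sigma-X(N-2\eta))$. So $0<\sigma\le X(N-2\eta)$. By (\ref{eta}) again,
$$(1+\eta-X)(N-2\eta)=\sigma\eta\le X\eta(N-2\eta).$$
The inequality gives $X\ge1$, and then the equality gives $\sigma\le N-2\eta$. \qed

Let $S$ be the set of $\alpha>0$ such that $\phi_\alpha$ is positive and nonincreasing on $[0,\infty)$ and $X$ is bounded.

\begin{prop}\label{count}
The set $S$ is at most countable. If $\alpha\in S\setminus\{\alpha_0\}$, then $\alpha>\alpha_0$ and $0<X_\infty<2$.
\end{prop}

\proof \step1{If $\alpha\in S\setminus\{\alpha_0\}$, then $P>1/2$ everywhere} We have $P\ge0$. Suppose that there is a first point $\sigma_1\ge0$ where $P\le1/2$. We claim that $G<0<H$ just to the right of $\sigma_1$.

If $\sigma_1=0$, then $P(0)\ne1/2$. Also $P(0)\neq0$, since otherwise $\phi\equiv1/n$ and $X$ is unbounded. The claim thus follows from (\ref{origin}). If $\sigma_1>0$, then (\ref{G}) gives $0\ge2G=N/2-H$ at $\sigma_1$. Equality would mean that $\phi$ has the same Cauchy data as $\phi_{\alpha_0}$. The claim again follows.

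As long as $G<0$, we have $0\le P<1/2$ and $H>0$, so that $-1\le\eta<0$. Then (\ref{Gdot}) gives $2\dot G\le(\sigma+O(1))G$. So $G$ stays negative and $|G|$ grows exponentially, contradicting $P\ge0$.

We conclude that $\alpha>\alpha_0$ and $1/\phi>\sigma/2$, that is, $X<2$. By (\ref{uniq}), $0<X_\infty<2$.

\step2{$S$ does not accumulate at $\alpha_0$} Let $\alpha\in S\setminus\{\alpha_0\}$. If $\eta\le0$ everywhere, then (\ref{origin}) and (\ref{Gdot}) give $G>0$ and $2\dot G\ge(\sigma+O(1))G$. This is impossible, as $P\to1/X_\infty$. Since $\eta\to0$ at infinity, $\eta$ thus has a positive maximum. By Lemma \ref{max}, it is attained in $(0,N)$. But $\eta=-N/(N+\sigma)$ for $\alpha=\alpha_0$, so $\eta<0$ on $[0,N]$ for all $\alpha$ close to $\alpha_0$.

\step3{Conclusion} Let $S'$ be the set of accumulation points of $S$ in $(\alpha_0,\infty)$. It is relatively closed, and the bound $0\le X\le2$ shows that $S'\subset S$. Let $\alpha\in S'$ and apply Lemma \ref{infty}(ii) with $A=2$. The analytic function $\alpha'\mapsto\dot X(\sigma_0)-h(X(\sigma_0))$ vanishes along a sequence tending to $\alpha$, hence near $\alpha$. So, for $\alpha'$ near $\alpha$, the pair $(X,\dot X)$ is uniformly close on $[\sigma_0,\infty)$ to that of $\phi_\alpha$. Since $X_\infty>0$ and $P>1/2$ for $\phi_\alpha$, it follows that $\phi_{\alpha'}$ is positive and decreasing, and $\alpha'\in S$. Thus $S'$ is also open. By Step~2, $S'$ is empty. \qed

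The following Liouville theorem is the source of the dichotomy in high dimensions.

\begin{prop}\label{liou}
Let $n\ge10$ and $\alpha>\alpha_0$. Then $\phi_\alpha$ has a first zero $y_\alpha<\infty$. On $(0,y_\alpha]$, we have $\phi_\alpha\le(1/\alpha+y^2/4)^{-1}$, and $\phi_\alpha-\phi_*$ has at most two zeros. In particular, $S=\{\alpha_0\}$.
\end{prop}

\proof \step1{A differential identity} Where $P>1/2$, set
$$\nu=\frac G{2P-1},\qquad z=1+\eta,\qquad j=2z-X,\qquad e=\sigma-N+8+4\eta-2X.$$
By (\ref{Gdot}),
\begin{equation}\label{Xi}
\Xi:=\frac2{\sigma^2X^2}\,(\sigma^2X^2\nu)^{\displaystyle\cdot}=2\dot\nu+4(1-\eta)\nu=e\nu-4\nu^2-2z\eta.
\end{equation}
Differentiating the last expression, we obtain
$$\dot\Xi=(e-8\nu)\dot\nu+\nu(\sigma+4\dot\eta+2X\eta)-2(1+2\eta)\dot\eta.$$
We substitute
$$\dot\nu=\tfrac12\Xi-2(1-\eta)\nu,\qquad\dot\eta=j\nu-z\eta,\qquad\sigma\nu=\Xi+4\nu^2+2z\eta+(N-8-4\eta+2X)\nu.$$
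This gives
$$\dot\Xi=\bigl(\tfrac e2-4\nu+2\eta-1\bigr)\Xi+16\nu^2+(N-8-14\eta-12\eta^2)\nu+8z\eta^2+(4+6\eta-4\nu)\,\nu(X-1).$$
Next, (\ref{G}) reads $2j\nu=N(X-z)+\sigma\eta+2\eta j$. Multiplying by $\nu$ and substituting $\sigma\nu$ once more, we find
$$(N+2\nu)\,\nu(X-1)=2\nu^2+4\eta\nu-2z\eta^2-\eta\,\Xi.$$
Eliminating $\nu(X-1)$, we arrive, for $\nu>0$, at
\begin{equation}\label{key}
\dot\Xi=b\,\Xi+\frac{\Pi}{N+2\nu},\qquad b=\frac e2-4\nu+2\eta-1-\frac{\eta(4+6\eta-4\nu)}{N+2\nu},
\end{equation}
where $\Pi=24\nu^3+a_2\nu^2+a_1\nu+a_0$ and
\begin{gather*}
a_2=18N-8-32\eta-24\eta^2,\qquad a_0=(1+\eta)\eta^2(8N-8-12\eta),\\
a_1=N(N-8)-(14N-16)\eta-(12N-48)\eta^2+24\eta^3.
\end{gather*}

\step2{$\Pi>0$ for $\nu>0$ and $|\eta|\le1$} Recall that $N\ge8$. If $-1\le\eta\le0$, then $a_2>0$, $a_0\ge0$ and $a_1\ge(2N+8)|\eta|$. If $0\le\eta\le1$, then
$$a_2\ge18N-64\ge10N,\qquad a_0\ge(8N-8)\eta^2\ge7N\eta^2.$$
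Moreover, $(12N-48)\eta-24\eta^2\le12N-72$ on $[0,1]$, and $N^2-18N+88>0$. Hence
$$a_1\ge\bigl(N(N-8)-26N+88\bigr)\eta\ge-16N\eta.$$
Therefore $\Pi\ge24\nu^3+N(10\nu^2-16\nu\eta+7\eta^2)>0$.

\step3{$\eta$ reaches the value $1$} By (\ref{origin}), $\nu$ and $\Xi$ are positive for small $\sigma>0$. As long as $\Xi>0$, the function $\sigma^2X^2\nu$ increases. So $\nu>0$, $P$ increases, $P>1/2$ and $\eta=PX-1>-1$. By (\ref{key}) and Step~2, $\Xi$ cannot vanish as long as $\eta\le1$.

Suppose that $\eta<1$ on $[0,\sigma^*)$. Then $X<2$ and $\dot X\ge-X$, so that $\sigma^*=\infty$. By Lemma \ref{infty} and (\ref{uniq}), $X\to X_\infty>0$ and $\eta=O(1/\sigma)$. By (\ref{G}), $G$ and $\nu$ are bounded. Hence $\Xi=O(\sigma)$ and $b=\sigma/2+O(1)$. But then (\ref{key}) forces $\Xi$ to grow exponentially, a contradiction.

So there is a first point $\sigma_1<\sigma^*$ where $\eta=1$. At this point $\Xi>0$, and (\ref{Xi}) gives $e>4\nu+4/\nu\ge8$. That is,
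\begin{equation}\label{s1}
\sigma_1>N-4+2X(\sigma_1).
\end{equation}

\step4{Conclusion} We claim that $\dot\eta\ge0$ on $[\sigma_1,\sigma^*)$. Otherwise let $\sigma_2=\inf\{\sigma\ge\sigma_1;\ \dot\eta<0\}$. Then $\eta\ge1$ on $[\sigma_1,\sigma_2]$, and Lemma \ref{max} applies at $\sigma_2$. It gives $X(\sigma_1)\ge X(\sigma_2)\ge1$ and $\sigma_1\le\sigma_2\le N-2$. This contradicts (\ref{s1}).

Thus $\eta\ge1$ and $X$ decreases on $[\sigma_1,\sigma^*)$. If $\sigma^*=\infty$, then $X_\infty=0$, contrary to (\ref{uniq}). So $\phi_\alpha$ vanishes at a finite point. On $[\sigma_1,\sigma^*)$ we have $P\ge2/X>1$. Hence $P>1/2$ on $[0,\sigma^*)$, which is the stated upper bound. Finally, $H$ is strictly decreasing on $[0,\sigma_1]$, so $\eta$ changes sign exactly once. Therefore $X$ first increases and then decreases, and it equals $1$ at most twice. \qed

\section{Convergence in similarity variables}

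For $\theta\le T$, set
$$W^\theta(y,s)=e^{-s}w(e^{-s/2}y,\theta-e^{-s}),\qquad\beta^\theta(s)=\frac1{W^\theta(0,s)}=e^sq(\theta-e^{-s}).$$
Up to the term $-\tilde\mu e^{-s}(nW^\theta+yW^\theta_y)$, the function $W^\theta$ solves
\begin{equation}\label{sim}
V_s=\tilde\Delta V-\tfrac y2V_y-V+(nV+yV_y)V.
\end{equation}
Let $c,C$ be the constants in (\ref{twow}). We denote by $\K$ the set of functions $V$ for which there is a continuous $\beta:\R\to[0,\infty)$ such that $V$ is a smooth radial solution of (\ref{sim}) in $\{(y,s);\ y\ge0,\ \beta(s)+y>0\}$ and
$$c\le(\beta(s)+y^2)V(y,s)\le C.$$
We put $V(0,s)=\infty$ when $\beta(s)=0$.

By (\ref{ode}) and Lemma \ref{mono}, we have $\beta^\theta-n\le(\beta^\theta)'\le\beta^\theta$ when $\theta-e^{-s}$ is close to $T$. Together with (\ref{twow}) and parabolic estimates, this gives the following compactness property. If $\theta_i\to T$, $s_i\to\infty$ and $\beta^{\theta_i}(s_i)$ is bounded, then a subsequence of $W^{\theta_i}(\cdot,s_i+\cdot)$ converges to some $V\in\K$. Convergence is meant in $C^{2,1}_{loc}(\{\beta(s)+y>0\})$, with $\beta^{\theta_i}(s_i+\cdot)\to\beta$ locally uniformly.

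By a {\it test profile} we mean a solution $\phi$ of (\ref{prof}) on a compact interval $J$, of one of two kinds:

(a) $J\subset(0,\infty)$, and $y^2\phi\in\{0,2C\}$ at both endpoints;

(b) $n\ge10$, $\phi=\phi_\alpha$ with $\alpha>\alpha_0$, and $J=[0,y_\alpha]$.

\noindent For $V\in\K$, let $Z_V(s)$ be the number of sign changes of $V(\cdot,s)-\phi$ in $J$. This difference never vanishes at a nonzero endpoint. In case (b), it is positive near $(0,s)$ if $\beta(s)=0$. So Lemma \ref{zero} applies locally in time: $Z_V$ is finite, nonincreasing, and drops across each multiple zero. If functions $W_i$ converge to $V$ in the above sense, then
\begin{equation}\label{ae}
\Z(W_i(\cdot,s)-\phi)\to Z_V(s)\quad\hbox{for a.e. $s$},
\end{equation}
because this holds at every time when all zeros are simple.

If $\mu>0$, the number $\Z(W^\theta-\phi)$ need not be monotone. The next lemma replaces its monotonicity.

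\begin{lem}\label{chain}
Let $\theta_i\to T$, $s_i^-\to\infty$ and $s_i^+-s_i^-\to\infty$. Assume that $\beta^{\theta_i}$ is bounded on $[s_i^-,s_i^+]$, uniformly in $i$, and that $W^{\theta_i}(\cdot,s_i^\pm+\cdot)\to V^\pm$. Then $\sup Z_{V^+}\le\min Z_{V^-}$ for every test profile.
\end{lem}

\proof Let $l=\min Z_{V^-}$. Call $s$ {\it $i$-good} if $\Z(W^{\theta_i}(\cdot,\tau)-\phi)\le l$ for a set of $\tau\in[s,s+1]$ of measure at least $1/2$. If $W^{\theta_i}(\cdot,s_i+\cdot)\to V$, then (\ref{ae}) and the monotonicity of $Z_V$ yield two facts:

-- if $Z_V(0)\le l$, then $s_i$ is $i$-good for all large $i$;

-- if $s_i$ is $i$-good for infinitely many $i$, then $Z_V(1)\le l$.

\noindent By compactness it follows that, for all large $i$, whenever $s\in[s_i^-,s_i^+]$ is $i$-good, so is $s+1$. Choose $a\ge0$ with $Z_{V^-}(a)=l$. Then $s_i^-+a$ is $i$-good for large $i$. By induction, for any given $a'\le0$, the interval $s_i^++[a'-2,a'-1]$ contains an $i$-good time for large $i$. The second fact now gives $Z_{V^+}(a')\le l$. \qed

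\begin{lem}\label{stat}
Let $V\in\K$. If $Z_V$ is constant for every test profile of kind (a), then $V_s\equiv0$.
\end{lem}

\proof Suppose that $V_s(y_0,s_0)\ne0$ with $y_0>0$. For $(y,s)$ near $(y_0,s_0)$, consider the solution of (\ref{prof}) with Cauchy data $(V,V_y)(y,s)$ at $y$. Let $\Psi(y,s)$ be its Cauchy data at $y_0$. By (\ref{sim}), at $(y_0,s_0)$ we have
$$\partial_s\Psi=(V_s,V_{ys}),\qquad\partial_y\Psi=(0,V_s).$$
So $\Psi$ is a local diffeomorphism. By Lemma \ref{null}(ii) with $A=2C$, one of these solutions is a test profile of kind (a). It is tangent to $V(\cdot,s)$ at $y$, so that $Z_V$ drops. This is a contradiction. \qed

\begin{prop}\label{conv}
As $\tau\to\infty$, $W^T(\cdot,\tau+\cdot)$ converges either to $\phi_\alpha$ for some $\alpha\in S$, or to $\phi_*$. In the first case $(T-t)/q(t)\to\alpha$, and in the second $(T-t)/q(t)\to\infty$.
\end{prop}

\proof By (\ref{ode}), $\beta^T\le n$. Let $V$ be a limit along some sequence $\tau_i\to\infty$. Applying Lemma \ref{chain} to two subsequences, with $V^+=V^-=V$, we see that $Z_V$ is constant. So $V$ solves (\ref{prof}) by Lemma \ref{stat}. If $V$ is unbounded, then $\beta\equiv0$, and $V=\phi_*$ by Lemma \ref{null}(i). Otherwise $V=\phi_\alpha$ with $\alpha\in S$, and $\beta\equiv1/\alpha$.

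The limit points of $\beta^T$ at infinity form an interval. By Proposition \ref{count}, this interval is at most countable. It is thus a single point, and this point determines $V$. \qed

\begin{prop}\label{rigid}
If $V\in\K$ and $\beta\equiv0$, then $V=\phi_*$.
\end{prop}

\proof By parabolic estimates, the time translates of $V$ converge along some sequences $s\to\pm\infty$ to elements $V^\pm\in\K$ with $\beta\equiv0$. Fix a test profile of kind (a). By (\ref{ae}) and monotonicity, $Z_V$ has finite limits at $\pm\infty$, and $Z_{V^\pm}$ is constant and equal to the corresponding limit. Lemmas \ref{stat} and \ref{null}(i) then give $V^+=V^-=\phi_*$. So the two limits of $Z_V$ agree, and $Z_V$ is constant. The same two lemmas give $V=\phi_*$. \qed

\section{Space-time behavior: proof of Theorems \ref{th1} and \ref{th2}}

The statement on $B(u_0)$ and estimate (\ref{two}) were proved in Section~4. By Proposition~\ref{conv}, either blowup is of type~I and $W^T$ tends to some $\phi_\alpha$, or it is of type~II, $q(t)=o(T-t)$ and $W^T$ tends to $\phi_*$.

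\step1{Type~I blowup} Here $(T-t)u(y\sqrt{T-t},t)\to F(y):=n\phi_\alpha+y\phi_\alpha'$, locally uniformly in $y\ge0$. By (\ref{two}), $F>0$. By Lemma \ref{infty},
$$y^2F(y)=4\dot X+2NX\to2NX_\infty=:L_0\quad\hbox{as }y\to\infty,$$
and $L_0$ determines $F$. Given $K>0$ and small $r\ge K\sqrt{T-t}$, estimate (\ref{ut}) yields
$$\bigl|r^2u(r,t)-r^2u(r,T-r^2/K^2)\bigr|\le CK^{-2}.$$
As $r\to0$, we have $r^2u(r,T-r^2/K^2)\to K^2F(K)$. Letting $K\to\infty$, we deduce that $r^2u(r,t)\to L_0$ when $r\to0$ and $r/\sqrt{T-t}\to\infty$. This proves the formula in Theorem \ref{th2}(ii), and shows that $L$ exists and equals $L_0$.

By Proposition \ref{count} and (\ref{uniq}), $L$ lies in a countable subset of $(0,4N]\setminus\{2N\}$, and $L=4N$ only for $F=F_0$. If $n\ge10$, then $F=F_0$ by Proposition \ref{liou}.

\smallskip
In the remaining steps, blowup is of type~II.

\step2{Convergence to the regular steady state} Let $t_i\to T$ and $q_i=q(t_i)$, and assume that
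\begin{equation}\label{slow}
q(t_i-q_i)/q_i\to1.
\end{equation}
Since $q$ is decreasing near $T$, the functions $w_i(r,t)=q_iw(\sqrt{q_i}\,r,t_i+q_it)$ are bounded for $-2\le t\le0$, and $w_i(0,t)\to1$ for $-1\le t\le0$. Any limit $\bar w$ solves (\ref{w}) with $\mu=0$, and $\bar w_t(0,t)=0$ on $(-1,0)$. If $\bar w_t$ were nonzero at some point with $-1<t<0$, we could apply Lemma \ref{zero} to $\bar w_t$ up to that radius, for nearby times, and find infinitely many drops. Hence $\bar w$ is the regular steady state with $\bar w(0)=1$. In terms of $u$,
\begin{equation}\label{inner}
\frac1{u(0,t_i)}\,u\Bigl(\frac x{\sqrt{u(0,t_i)}},t_i\Bigr)\to\Phi(x)\quad\hbox{locally uniformly in }\R^n.
\end{equation}

\step3{Type~II blowup requires $n\ge10$} Suppose that $q(t+q(t))\le(1-\eps)q(t)$ for some $\eps>0$ and all $t$ near $T$. Iterating the map $t\mapsto t+q(t)$, we would get $T-t\le q(t)/\eps$, which is false. So $q(\tau_i+q(\tau_i))/q(\tau_i)\to1$ for some $\tau_i\to T$, and $t_i=\tau_i+q(\tau_i)$ satisfies (\ref{slow}).

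If $n\le9$, then $\bar w-2r^{-2}$ changes sign infinitely often, since $(2,2N)$ is a focus. Also $q_iw_*(\sqrt{q_i}\,r)\to2r^{-2}$. So the number of sign changes of $w(\cdot,t_i)-w_*$ near $r=0$ is unbounded. This contradicts Lemma~\ref{mono}.

\step4{We have $q'(t)\to0$ as $t\to T$} Otherwise there are $\alpha>\alpha_0$ and $t_i\to T$ with $q'(t_i)\le-2/\alpha$. We use the test profile $\phi_\alpha$, and we shift the center of the similarity variables. Set
$$\theta_i=t_i+\alpha q(t_i),\qquad s_i=-\log(\theta_i-t_i),\qquad W_i=W^{\theta_i}.$$
Then $\theta_i<T$ for large $i$, and
$$W_i(0,s_i)=\alpha,\qquad\partial_sW_i(0,s_i)=-\alpha-\alpha^2q'(t_i)\ge\alpha.$$
Along a subsequence, $W_i(\cdot,s_i+\cdot)\to V\in\K$, with $V(0,0)=\alpha$ and $V_s(0,0)>0$.

Let $s_i^-=-\frac12\log(T-t_i)$. Then $s_i-s_i^-\to\infty$ and $(T-\theta_i)e^{s_i^-}\to0$. Hence $W_i(\cdot,s_i^-+\cdot)\to\phi_*$ by Proposition \ref{conv}. For $t\le t_i$, (\ref{ode}) gives $q(t)\le q(t_i)+n(t_i-t)\le n(\theta_i-t)$, so that $\beta^{\theta_i}\le n$ on $[s_i^-,s_i]$. Lemma \ref{chain} and Proposition \ref{liou} thus yield $Z_V\le2$.

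For small $s<0$, the function $V(\cdot,s)-\phi_\alpha$ is negative at $0$ and positive at $y_\alpha$. So $Z_V(s)$ is odd, and equals $1$. As there is a multiple zero at $(0,0)$, we get $Z_V(s)=0$ for $s>0$. In particular, $V(0,s)\ge\alpha$ for all $s\ge0$.

Since $\theta_i<T$, we have $W_i(0,s)\to0$ as $s\to\infty$. Let $s_i^+>s_i$ be the first time when $W_i(0,s)=\alpha/2$. The preceding bound on $V(0,s)$ shows that $s_i^+-s_i\to\infty$. Also $\beta^{\theta_i}\le2/\alpha$ on $[s_i,s_i^+]$. By Lemma \ref{chain}, any limit $V^+$ of $W_i(\cdot,s_i^++\cdot)$ satisfies $Z_{V^+}\equiv0$. But $V^+(\cdot,0)-\phi_\alpha$ is negative at $0$ and positive at $y_\alpha$, a contradiction.

\step5{Conclusion} By Step 4, (\ref{slow}) and (\ref{inner}) hold for every sequence $t_i\to T$. It remains to consider $(r_i,t_i)\to(0,T)$ with $r_i^2/q(t_i)\to\infty$. Take $\theta_i=t_i$ and $s_i=-2\log r_i$. By Step~4, for each fixed $s$,
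$$\beta^{\theta_i}(s_i+s)=e^sr_i^{-2}\,q(t_i-e^{-s}r_i^2)=e^sr_i^{-2}q(t_i)+o(1)\to0.$$
Proposition \ref{rigid} gives $W^{\theta_i}(\cdot,s_i+\cdot)\to\phi_*$. Hence $r_i^2u(r_i,t_i-e^{-s}r_i^2)\to2N$ for each $s$. Using (\ref{ut}) and letting $s\to\infty$, we obtain $r_i^2u(r_i,t_i)\to2N$.

Since $|x|^2\Phi(x)\to2N$ at infinity, this and (\ref{inner}) prove the formula in Theorem \ref{th2}(iii). They also show that $L=2N$. Together with Steps 1 and 3, this proves both theorems. \qed

\section{Occurrence of the two types: proof of Theorem \ref{th3}}

{\sc Proof of Theorem \ref{th3}(i).} By Proposition \ref{known}(i) and the strong maximum principle, $w_t>0$ in the interior. Suppose that blowup is of type~II, so that $W^T\to\phi_*$. Set
$$h(y,s)=e^{-2s}w_t(e^{-s/2}y,T-e^{-s})\,\exp\Bigl(\frac12\int_1^y\xi\bigl(W^T(\xi,s)-\tilde\mu e^{-s}-\phi_*(\xi)\bigr)d\xi\Bigr).$$
On each compact interval $J\subset(0,\infty)$, the function $h$ is positive, and it is bounded as $s\to\infty$ by (\ref{ut}). Differentiating (\ref{w}) in time, we find that $h_s=\mathcal Lh+o(1)h$ on $J$, where
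$$\mathcal L=\partial_y^2+\Bigl(\frac{n+3}y-\frac y2\Bigr)\partial_y+\frac{4(n-1)}{y^2}-2.$$
The exponential factor serves to remove the error in the first order coefficient.

The operator $\mathcal L$ is symmetric for the weight $y^{n+3}e^{-y^2/4}$, and $\mathcal L(y^{-4})=4y^{-6}$. As $n>6$, the functions $y^{-4}$ and $y^{-5}$ are square integrable for this weight. Cutting off $y^{-4}$ near $0$ and $\infty$, we see that the largest Dirichlet eigenvalue $\lambda$ of $\mathcal L$ is positive on a suitable $J$. Let $\psi>0$ be the corresponding eigenfunction. Comparison gives $h\ge\eps e^{\lambda s/2}\psi$ for large $s$ and some $\eps>0$. This contradicts the boundedness of $h$. \qed

{\sc Proof of Theorem \ref{th3}(ii).} Let $w^\lambda$ correspond to $u_0=\lambda\varphi$, and let $\Lambda$ be the set of $\lambda>0$ for which the solution is global. We use the standard continuous dependence of $w^\lambda$ on $\lambda$, in the uniform norm on compact subintervals of the existence interval.

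\step1{$\Lambda$ is nonempty, bounded and open} Mass conservation gives $w^\lambda\le C\lambda r^{-n}$. By (\ref{super}) and comparison in large balls, the solution is global if
\begin{equation}\label{trap}
w^\lambda(r,t_0)\le(b+r^2)^{-1}\quad\hbox{for all $r\ge0$, for some $t_0\ge0$ and $b>0$}.
\end{equation}
This holds with $t_0=0$ if $\lambda$ is small. By Proposition \ref{known}(iii), $\Lambda$ is bounded.

Let $\lambda\in\Lambda$. Applying Proposition \ref{known}(iii) to the data $\rho^2u(\rho x,t)$, for all $\rho,t>0$, we obtain $r^2w^\lambda\le A$ for some $A=A(n)\ge1$. Let $\delta$ be given by Lemma \ref{eps}. Choose $\rho$ so large that $r^2w^{\lambda'}\le\delta$ for $r\ge\rho$ and all $\lambda'\le2\lambda$. After rescaling, Lemma \ref{eps} gives
$$w^\lambda(r,3\rho^2)\le(\rho^2+r^2)^{-1},\qquad0\le r\le\rho.$$
Since $\delta\le1/3$, condition (\ref{trap}) holds for all $\lambda'$ close to $\lambda$, with $t_0=3\rho^2$ and $b=\rho^2/2$. So $\Lambda$ is open.

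\step2{Solutions close to a type~I solution blow up} Suppose that $w^\lambda$ has type~I blowup at time $T$. By Propositions \ref{conv} and \ref{liou}, $W^T\to\phi_{\alpha_0}$ locally uniformly. Let $\alpha=2\alpha_0$. By Proposition \ref{liou},
$$\frac13\,\phi_\alpha\Bigl(\frac y{\sqrt3}\Bigr)\le\Bigl(\frac3\alpha+\frac{y^2}4\Bigr)^{-1}<\phi_{\alpha_0}(y),\qquad0\le y\le\sqrt3\,y_\alpha.$$
Take $t_0$ close to $T$, and set $T'=t_0+3(T-t_0)$ and $\underline w=(T'-t)^{-1}\phi_\alpha(r/\sqrt{T'-t})$. Then $w^\lambda>\underline w$ at time $t_0$, for $r\le y_\alpha\sqrt{T'-t_0}$. The same holds for $w^{\lambda'}$ if $\lambda'$ is close to $\lambda$. The function $\underline w$ solves (\ref{w}) in $\{r\le y_\alpha\sqrt{T'-t}\}$ and vanishes on the lateral boundary. By comparison, $w^{\lambda'}$ blows up no later than $T'$.

\step3{Conclusion} By Step 1, $\lambda^*=\sup\Lambda\in(0,\infty)$ and $\lambda^*\notin\Lambda$. So the corresponding solution blows up in finite time. Since $\lambda^*$ is a limit of points of $\Lambda$, Step~2 shows that the blowup is of type~II. \qed

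\end{document}
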